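\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Kab}{K^{\rm ab}}
\newcommand{\KK}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathsf F}
\newcommand{\hhat}{\hat h}
\newcommand{\hF}{h_{\rm Fal}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Uniform height bounds over abelian extensions]
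{Uniform lower bounds for the canonical height on abelian varieties
over abelian extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field, $F$ a finite extension of its maximal abelian
extension $\Kab$, and $A$ any abelian variety defined over $F$. We bound the
canonical height of the non-torsion points of $A(F)$ from below by the
reciprocal of a polynomial in $[F:\Kab]$ and the Faltings height of $A$. The
polynomial depends only on $\dim A$ and $[K:\Q]$. This extends theorems of
Baker, Silverman and Baker--Silverman, in which $A$ is a fixed variety over
$K$ and $F=\Kab$. We also bound the torsion subgroup of $A(F)$ polynomially
when $A$ has no factor with complex multiplication.
\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraic closure $\Qbar$ of $\Q$, and write $\Kab$ for the maximal
abelian extension of a number field $K\subset\Qbar$. For an abelian variety
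$A/\Qbar$ with stable Faltings height $\hF(A)$, put
$h(A)=\max\{1,\hF(A)\}$.

Baker \cite[Theorem 1.1]{Ba} proved that on an elliptic curve $E/K$ with
complex multiplication, the non-torsion points of $E(\Kab)$ have canonical
height at least some $C(E/K)>0$. Over a number field much more is known: there
are lower bounds for all abelian varieties at once, polynomial in the degree
of the field and the height of the variety (Masser \cite{Ma1,Ma2}; see
Gaudron--R\'emond \cite{GR} for explicit versions). Our main result is a bound
of this shape with $\Kab$ as the ground field.

\begin{theorem}\label{main}
Given $g,d\ge1$, there are $c,\kappa>0$, depending only on $g$ and $d$, with
the following property. Let $K$ be a number field of degree at most $d$, and
let $F$ be an extension of $\Kab$ of finite degree $D$. Let $A/F$ be an
abelian variety of dimension $g$, with a symmetric ample line bundle
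$\mathcal L$ defined over $F$. Then every non-torsion point $P\in A(F)$
satisfies
\[
\hhat_{\mathcal L}(P)\ \ge\ \frac{c}{\bigl(D\,h(A)\bigr)^{\kappa}}.
\]
\end{theorem}

\begin{remark}
The variety $A$ need not be defined over $K$, and the degree of its field of
moduli does not enter. There is no hypothesis on its reduction or its
endomorphisms. Theorem~\ref{general} below allows some ground fields larger
than $\Kab$.
\end{remark}

Baker's theorem was modelled on results of Amoroso--Dvornicich \cite{AD} and
Amoroso--Zannier \cite{AZ} for $\mathbb G_m$. It was extended to all elliptic
curves by Silverman \cite{Si}, and to all abelian varieties by
Baker--Silverman \cite{BS}. For a fixed variety with complex multiplication,
Ratazzi \cite{Ra} and Carrizosa \cite{Ca} allow $D>1$, with an essentially
optimal exponent. In all these results the constant depends on $A/K$. For CM
elliptic curves over $K$ and $D=1$, Jenvrin \cite{Je} gave an explicit constant
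depending only on $d$ and, exponentially, on the height of the $j$-invariant.
He asked whether the Chebotarev theorem, which brings in the discriminant of
$K$, can be avoided in higher dimension. Our proof of Theorem~\ref{main} does
not use it.

Letting $A$ vary gives a single gap for infinite families.

\begin{cor}
Given $g,d,B$, there is $C>0$ such that $\hhat_{\mathcal L}(P)\ge C$ whenever
$[K:\Q]\le d$, the pair $(A,\mathcal L)$ is defined over $\Kab$, $\dim A=g$,
$\hF(A)\le B$, and $P\in A(\Kab)$ is not torsion.
\end{cor}

This applies, for example, to the curves $y^2=x(x-1)(x-\lambda)$, where
$\lambda\neq0,1$ runs over the abscissas of the torsion points of a fixed CM
elliptic curve. Theorem~\ref{main} also treats all CM elliptic curves
simultaneously. If $E$ has multiplication by an order of any conductor in the
imaginary quadratic field $k$, it has a model over $k^{\rm ab}$. The
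non-torsion points of $E(k^{\rm ab})$ then have height at least
$c\,h(E)^{-\kappa}$, with absolute constants $c$ and $\kappa$.

Our second result is a uniform version of Zarhin's finiteness theorem for
torsion over $\Kab$ \cite{Za2}.

\begin{theorem}\label{torsion}
Given $g$ and $K$, there are $c,\kappa>0$ with the following property. Let
$[F:\Kab]=D$, and let $A/F$ be an abelian variety of dimension $g$ such that
$A_{\Qbar}$ has no nonzero abelian subvariety with complex multiplication.
Then $\#A(F)_{\rm tors}\le c\,(D\,h(A))^{\kappa}$.
\end{theorem}

We briefly describe the proofs and their sources. As in \cite{AD,AZ,Ba}, we use
a congruence between $P$ and a conjugate $\sigma P$, where $\sigma$ is a
Frobenius element or lies in a last ramification group. Here $\sigma P$ lies on
another variety $\sigma A$, so we work on $A\times\sigma A$. Ferraguti and
Pagano \cite{FP}, for a fixed dynamical system, apply equidistribution to such
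pairs and then again on the subvariety that obstructs it. We follow this
pattern, replacing equidistribution by an interpolation determinant and a zero
estimate of the kind used in \cite{Ma1}. We remove the ambiguity caused by
torsion points with a combination of conjugates, an idea of
Amoroso--David--Zannier \cite{ADZ}. The main new difficulty is that wild inertia
may move $A$ inside its isogeny class. We show that each prime where this
happens forces a drop in the Faltings height, so that there are few such primes.

Our exponent $\kappa$ is large, and we have not computed it or $c$. We do not
approach the exponent in David's relative Lehmer conjecture
\cite[Conjecture 0.2]{BS}, and we do not answer Baker's question
\cite[\S1]{Ba} about the field generated by all torsion points of $A$.

\section{Background facts on canonical heights}\label{background}

For $\ell$ a prime or $\infty$, let $\Sigma_\ell$ be the set of embeddings
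$\iota:\Qbar\to\C_\ell$, with its Galois-invariant probability measure $\mu$.
An integral with no domain is summed over all $\ell$.

Line bundles on abelian varieties will be symmetric and rigidified at the
origin. Such a bundle $M$ on $B/\Qbar$ has a canonical metric at each $\iota$.
These metrics are compatible with tensor products, homomorphisms and Galois
conjugation, and at a place of good reduction they come from the abelian
scheme. For a nonzero element $u$ of the fiber of $M$ at $y\in B(\Qbar)$,
\begin{equation}\label{product}
\int\log\|u\|_\iota=-\hhat_M(y).
\end{equation}
See \cite[Chapter 9]{BG}. For a section $f$, we write $\|f\|$ for the supremum
of $\|f(y)\|$ over $B(\C_\ell)$.

Let $M$ be ample, and let $B[M]$ be the kernel of its polarization, of order
$h^0(M)^2$. For $t\in B[M]$, choose a lift $U_t$ of finite order in the theta
group. The $U_t$ act irreducibly on $H^0(B,M)$ \cite{Mu}, and
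$\|U_tf(y)\|=\|f(y+t)\|$.

For sections $\theta_0,\dots,\theta_N$ of $M$ over $\Qbar$ without common zero,
put
\[
\beta_\iota=\sup_{y}\Bigl|\log\max_i\|\theta_i(y)\|_\iota\Bigr|.
\]
We say that an ample $M$ has \emph{size at most $\Theta$} if $h^0(M)\le\Theta$
and $\int\beta_\iota\le\Theta$ for some such sections. The quantity
$\beta_\iota$ is subadditive under products of families of sections, and does
not increase under pull-back by a homomorphism.

\medskip

Let $S/\Q$ be the moduli scheme of principally polarized abelian varieties
$(A,\lambda)$ of dimension $g$ with a basis of $A[12]$, and let $\A\to S$ be the
universal family. Put $L=((1,\lambda)^*\mathcal P)^{2}$, where $\mathcal P$ is
the Poincar\'e bundle. Geometrically, $L=L_0^4$ for any symmetric $L_0$ inducing
$\lambda$, so $L$ is very ample and normally generated. On the fibers of $\A$,
degrees and the height $\hhat$ are taken with respect to $L$.

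Because of the level structure, the fiber over $s$ is semistable over $\Q(s)$
\cite[IX.4.7]{SGA}. Hence wild inertia above $p$ acts trivially on its torsion
of order prime to $p$. Homomorphisms between the fibers over $s$ and $s'$ are
defined over $\Q(s,s')$ \cite{Sb}.

\begin{lemma}\label{size}
On any fiber $A$ of $\A$, the bundle $L$ has size at most $c(g)h(A)$.
\end{lemma}

\begin{proof}
Cover $S$ by finitely many affine open sets over which the direct image of $L$
has a basis $(\theta_i)$. Over each one, $[2]^*\theta_i=G_i(\theta)$ for quartic
forms $G_i$ with regular coefficients. By the Nullstellensatz, a power of each
$\theta_i$ lies in the ideal generated by the $G_j(\theta)$. So
$u=\log\max_i\|\theta_i\|_\iota$ satisfies
\[
|u(2y)-4u(y)|\le c\log^+|s|_\iota+c_\ell .
\]
Here $|s|_\iota$ is the largest absolute value of an affine coordinate of $s$,
and $c_\ell=0$ for almost all $\ell$. Since $u$ is bounded, $3\beta_\iota$ is at
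most the right side. Its integral is bounded linearly in the Weil height of $s$,
which is $O(h(A))$ by Faltings' comparison theorem \cite[\S3]{Fa}.
\end{proof}

Next we recall how the Faltings height changes under isogeny. Let $\G$ be a
finite flat commutative group scheme over the integers $O$ of a complete
discretely valued subfield of $\C_p$. Let $\Delta(\G)\in O$ generate the Fitting
ideal of $e^*\Omega_{\G/O}$. Up to units, $\Delta$ is multiplicative in exact
sequences, and it generates the different of the coordinate ring $O(\G)$
\cite[Appendice]{Ry1}. In other words, $\Delta(\G)^{-1}$ times the trace form is
perfect. Therefore
\begin{equation}\label{measure}
\Delta(\G)^{-1}\sum_{y\in\G(\C_p)}f(y)\in O\quad\text{for }f\in O(\G),
\qquad \Delta(\G)\mathbf 1_{\{0\}}\in O(\G).
\end{equation}

For a finite subgroup $G$ of a semistable abelian variety, let $G^f$ consist of
those points which extend to integral points of the identity component of the
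N\'eron model. Put $\delta(G)=-\log|\Delta(\G^f)|$, where $\G^f$ is the closure
of $G^f$. This is nonnegative and is additive under composition of isogenies.
Moreover,
\begin{equation}\label{defect}
\partial(G_1,G_2):=\delta(G_1+G_2)+\delta(G_1\cap G_2)-\delta(G_1)-\delta(G_2)
\ge0.
\end{equation}
Indeed, we may assume $G_1\cap G_2=0$. With $G=G_1+G_2$, apply the first part of
\eqref{measure} on $\G_2^f$ to the function
$\Delta(\G^f/\G_1^f)\mathbf 1_{G_1^f}$.

For $A/\Qbar$ and a finite subgroup $G$, Faltings' formula \cite[Lemma 5]{Fa}
reads
\begin{equation}\label{isogeny}
\hF(A/G)=\hF(A)+\tfrac12\log\#G-\sum_p\int_{\Sigma_p}\delta_\iota(G).
\end{equation}
Define
\[
m_p(A)=\hF(A)-\inf\{\hF(A/G):G\text{ a finite $p$-subgroup of }A\}\ge0.
\]
The primary parts of $G$ contribute additively to \eqref{isogeny}, and $\hF$ is
bounded below in dimension $g$. Hence
\begin{equation}\label{budget}
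\sum_p m_p(A)\le c(g)h(A).
\end{equation}

\medskip

Finally we need some facts about bad reduction. Let $B$ be semistable over a
complete discretely valued field $\F\subset\C_p$ with algebraically closed
residue field, integers $O$ and uniformizer $\varpi$. Raynaud's uniformization
\cite{BL} gives $B=\tilde B/Y$, where $\tilde B$ is an extension of an abelian
scheme over $O$ by a split torus $\mathbb T$, and $Y$ is a lattice. The integral
points of $\tilde B$ are those of the identity component of the N\'eron model.
Galois acts trivially on $\tilde B(\C_p)$ modulo integral points, and
$\tilde B(\F)=\tilde B(O)+\mathbb T(\F)$.

Suppose $B$ is principally polarized by $L_0$, with nonzero section $\theta$.
Then $Y$ carries the integral, positive definite monodromy pairing
$[\ ,\ ]$. The tropicalization homomorphism $\trop:B(\C_p)\to Y_\R/Y$ maps
$B[N]$ onto $\frac1NY/Y$, and maps $B(\F)$ into $Y^*/Y$, where $Y^*$ is the dual
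lattice. By the theory of non-archimedean theta functions \cite{FRSS,dJS}, there
is $\nu\in Y_\R$ such that
\begin{equation}\label{theta}
\|\theta(y)\|\le\|\theta\|\cdot|\varpi|^{\frac12\dist(\trop y+\nu,\,Y)^2}.
\end{equation}

Let $I$ be the mean of $\dist(\cdot,Y)^2$ on $Y_\R/Y$. For a semistable
principally polarized $A$ over a number field, \cite[Theorem A]{dJS} gives
\[
\sum_p\int_{\Sigma_p}I_\iota\log|\varpi_\iota|^{-1}\le c(g)h(A).
\]
Let $\lambda_1$ be the minimum of $[y,y]$ on $Y\setminus\{0\}$, with
$\lambda_1=0$ in the case of good reduction. If $Y\neq0$, the ball of radius
$\sqrt{\lambda_1}/4$ fills at most half of $Y_\R/Y$, so $I\ge\lambda_1/32$. Thus
\begin{equation}\label{period}
\int_{\Sigma_p}\lambda_{1,\iota}\log|\varpi_\iota|^{-1}\le c(g)h(A).
\end{equation}

\section{Preliminary lemmas}

The first lemma takes the place of $p$-adic equidistribution. It makes no
assumption on the reduction.

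\begin{lemma}\label{det}
There is $\kappa=\kappa(g)$ with the following property. Let $B/\Qbar$ have
dimension at most $2g$, let $M$ be ample of size at most $\Theta$, where
$\Theta\ge2$, and let $x\in B(\Qbar)$. Let $p$ be a prime, and let
$\Omega\subset\Sigma_p$ have measure at least $1/\Theta$. Suppose that for each
$\iota\in\Omega$ there is a nonzero section $\Phi$ of $M$ over $\C_p$ with
\[
\|\Phi(mx)\|\le e^{-1/\Theta}\|\Phi\|\qquad\text{for all }m\in\Z.
\]
Then either $\hhat_M(x)\ge\Theta^{-\kappa}$, or $mx\in C$ for some
$1\le m\le\Theta^\kappa$ and some abelian subvariety $C\ne B$ with
$\deg_MC\le\Theta^\kappa$.
\end{lemma}

\begin{proof}
After shrinking $\Omega$, we may assume that $\beta_\iota\le2\Theta^2$ on
$\Omega$ and $\mu(\Omega)\ge1/(2\Theta)$. In Steps 1 and 2 we fix
$\iota\in\Omega$. The integers chosen there do not depend on $\iota$.

\smallskip\noindent\emph{Step 1: translates of $\Phi$.}
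Let $r$ be a square and put $\Psi=\Phi^r$. Choose a linear form $\xi$ on
$H^0(M^r)$ with $\xi(\Psi)=1$ and norm at most $2/\|\Psi\|$. By Schur's lemma,
\[
h^0(M^r)\,f=\sum_{t\in B[M^r]}\xi(U_t^{-1}f)\,U_t\Psi
\qquad\text{for }f\in H^0(M^r).
\]
Given $y$, one of the sections $f=[\sqrt r]^*\theta_i$ has
$\|f(y)\|\ge e^{-2\beta_\iota}\|f\|>0$. Hence
\[
\max_t\|\Psi(y+t)\|\ge \frac{e^{-2\beta_\iota}}{2h^0(M^r)}\|\Psi\|.
\]
We may therefore fix $r$, bounded by a power of $\Theta$, such that
\begin{equation}\label{cover}
\max_{t\in B[M^r]}\|\Phi(y+t)\|\ge e^{-1/(4\Theta)}\|\Phi\|
\qquad\text{for all }y\in B(\C_p).
\end{equation}
Put $R=\#B[M^r]$.

\smallskip\noindent\emph{Step 2: many sections are small on $\Z x$.}
Let $j$ be a multiple of $r$ such that $k=2j$ is a square. On $V=H^0(M^j)$
consider the two norms $\|f\|$ and $\|f\|'=\|\Phi^jf\|/\|\Phi\|^j$. Call a basis
$(e_i)$ \emph{almost orthogonal} for a norm if
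$\max_i\|c_ie_i\|\le2\|\sum c_ie_i\|$ for all scalars $c_i$. Two ultrametric
norms have a common almost orthogonal basis \cite[\S1]{BE}.

Put $\epsilon=\frac14e^{-j/(4\Theta)}$. Let $V_1$ be spanned by the basis vectors
with $\|e_i\|'>\epsilon\|e_i\|$, and $V_2$ by the others. Then
\[
\|f\|'\ge\tfrac{\epsilon}{2}\|f\|\ \text{ on }V_1,\qquad
\|f\|'\le2\epsilon\|f\|\ \text{ on }V_2.
\]
By \eqref{cover}, every $f\in V$ satisfies
$\max_{t\in B[M^r]}\|U_tf\|'\ge4\epsilon\|f\|$. So $\bigcap_tU_t^{-1}V_2=0$, and
$\dim V_1\ge\dim V/R$. Put $n=h^0(M^k)$. The subspace $V_3=\Phi^jV_1$ of
$H^0(M^k)$ has dimension at least $n/(4^gR)$, and
\begin{equation}\label{small}
\|f(mx)\|\le8e^{-3j/(4\Theta)}\|f\|\qquad\text{for }f\in V_3,\ m\in\Z.
\end{equation}

\smallskip\noindent\emph{Step 3: the determinant.}
Put $N_0=\deg_{M^k}B$ and $N=N_0\dim B$. Suppose that no nonzero section of $M^k$
vanishes at all of $0,x,\dots,Nx$. By irreducibility, $H^0(M^k)$ has a basis
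$f_1,\dots,f_n$ over $\Qbar$ consisting of sections $U_t[\sqrt k]^*\theta_i$.
These have norm at most $e^{\beta_\iota}$ at every $\iota$. Choose
$0\le m_1,\dots,m_n\le N$ with $u=\det(f_i(m_lx))\neq0$.

At every $\iota$ we have $\frac1n\log\|u\|_\iota\le\beta_\iota$, with an extra
term $\log n$ if $\iota$ is archimedean. For $\iota\in\Omega$, expand the $f_i$
in an almost orthogonal basis which contains a basis of $V_3$. Then
\eqref{small} gives
\[
\frac1n\log\|u\|_\iota\le\beta_\iota+\log16-\frac{3j}{4^{g+1}R\Theta}.
\]
Integrating and using \eqref{product}, we obtain
\[
kN^2\hhat_M(x)\ge\frac{3j}{2\cdot4^{g+1}R\Theta^2}-\Theta-\log(16n).
\]
Fix $j$, bounded by a power of $\Theta$, so that the right side is at least $1$.
This gives the first alternative.

\smallskip\noindent\emph{Step 4: the zero estimate.}
Otherwise, for this $j$, some divisor $Z\in|M^k|$ contains $0,x,\dots,Nx$. By
B\'ezout's theorem, the $M^k$-degrees of the components of any intersection of
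translates of $Z$ have sum at most $N_0$. The sets
\[
Z_i=\bigcap_{0\le m\le iN_0}(Z-mx),\qquad 0\le i\le\dim B,
\]
contain $0$, so $\dim Z_i=\dim Z_{i+1}$ for some $i$. Let $X$ be a component of
$Z_{i+1}$ of this dimension, and let $\Gamma$ be its stabilizer. The translates
$X+mx$ with $0\le m\le N_0$ are components of $Z_i$. Two of them coincide, so
$mx\in\Gamma$ for some $1\le m\le N_0$.

The set $\{y:X+y\subset Z_i\}$ is an intersection of translates of $Z$, and is
also a finite union of cosets of $\Gamma$. Hence
$[\Gamma:\Gamma^0]\deg_{M^k}\Gamma^0\le N_0$, and the second alternative holds
with $C=\Gamma^0$.
\end{proof}

We now set up the Galois theory. Let $[K:\Q]\le d$, and let $\KK/K$ be a Galois
extension such that all $b$-th powers in $\Gal(\KK/K)$ are central. The main case
is $\KK=\Kab$ and $b=1$. Put $\N=\Gal(\Qbar/\KK)$.

For $x\in\A(\Qbar)$, let $[x]$ be its class modulo the torsion of its fiber. In
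particular, $[x]$ determines the point of $S$ below $x$. If $z$ is a point or
such a class, let $D(z)$ be the cardinality of the orbit $\N z$.

Let $v$ be a place of $K$ above a prime $p>b$, with uniformizer $\pi$ and residue
field of order $q$. Embed $K_v$ in $\C_p$, and let $\Sigma_v\subset\Sigma_p$
consist of the extensions of the resulting embedding of $K$. Thus
$\mu(\Sigma_v)\ge1/d$. The \emph{proportion} of a subset of $\Sigma_v$ is its
measure divided by $\mu(\Sigma_v)$. Let $\breve K_v$ be the completed maximal
unramified extension of $K_v$.

For $\sigma\in\Gal(\overline{K_v}/K_v)$ and $\iota\in\Sigma_v$, put
$\sigma_\iota=\iota^{-1}\sigma\iota\in\Gal(\Qbar/K)$. If $\sigma$ is a $b$-th
power, then $\sigma_\iota$ modulo $\N$ is independent of $\iota$. Consequently
\begin{equation}\label{few}
\iota\mapsto\sigma_\iota z\quad\text{takes at most $D(z)$ values.}
\end{equation}
This applies to every element of the wild inertia group $W$, since $W$ is
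pro-$p$. For $n\ge0$, let $W_n\subset W$ be the inverse image of
$1+\pi^{n+1}O_{K_v}$ under local class field theory. Then $W_0=W$, and for
$n\geq1$ the group $W_{n-1}/W_n$ is elementary abelian of order $q$.

\begin{lemma}\label{level}
If $D(z)<p$, the group $\{\tau\in W:\tau_\iota z=z\}$ is independent of
$\iota\in\Sigma_v$ and contains some $W_n$. Denote the least such $n$ by
$n_v(z)$. If $x$ is a point with $n_v(x)=0$, then $\breve K_v\cdot\iota K(x)$ is
tame over $\breve K_v$, of degree at most $bqD(x)$.
\end{lemma}

\begin{proof}
The stabilizer of the set $\N z$ in $W$ is open and independent of $\iota$. It is
a pro-$p$ group acting on fewer than $p$ elements, so it fixes $z$. The Sylow
pro-$p$ subgroup of $\Gal(\KK/K)$ is central, and hence is a direct factor. So
$W\to\Gal(\KK/K)$ kills $\bigcap_nW_n$, and the stabilizer contains some $W_n$ by
compactness.

Let $t$ be an inertia element that generates tame inertia. Frobenius conjugates
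$t$ to $t^q$ modulo $W$, while $t^b$ is central in $\Gal(\KK/K)$. If $n_v(x)=0$,
it follows that $t^{b(q-1)}$ preserves $\N x$. This bounds the inertia orbit
of $x$.
\end{proof}

The next lemma is a form of the congruence in \cite{AD,AZ}.

\begin{lemma}\label{LT}
Let $n\ge1$ and $H=W_{n-1}/W_n$. Every finite extension of $\breve K_v$ fixed by
$W_n$ lies in another one, $\F'$, on which $H$ acts faithfully, and which has a
uniformizer $\varpi$ with
\[
|\tau\varpi/\varpi-1|=\eta:=|\pi|^{(1-q^{-n})/(q-1)}\le p^{-1/(dq)}
\qquad\text{for }1\ne\tau\in H.
\]
In particular, $|\tau z-z|\le\eta$ for all integral $z\in\F'$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a Lubin--Tate point of exact order $\pi^{n+1}$. The fixed field of
$W_n$ is the maximal tame extension of $\breve K_v(\zeta)$. So we can take
$\F'=\breve K_v(\varpi)$, where $\varpi^e=\zeta$ and $p\nmid e$.

For $\tau\ne1$, the points $\tau\zeta$ and $\zeta$ differ in the formal group by
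a point of exact order $\pi$. Thus $|\tau\zeta-\zeta|=|\pi|^{1/(q-1)}$, whereas
$|\zeta|=|\pi|^{1/(q^n(q-1))}$. Finally, $\tau\varpi/\varpi$ is a principal unit
whose $e$-th power is $\tau\zeta/\zeta$, so the two are equally far from $1$.
\end{proof}

The last lemma will turn the motion of a subgroup under wild inertia into a drop
in the Faltings height. In view of \eqref{budget}, it is essential that the lower
bound does not tend to $0$ as $p$ grows.

\begin{lemma}\label{drop}
Let $\F'$ be as in Lemma~\ref{LT}, put $\F=(\F')^H$, and let $B/\F$ be a
semistable abelian variety. Let $G\subset B$ be a finite $p$-subgroup defined
over $\F$, with $G=G_1\oplus G_2$ over $\F'$. Suppose that $G_2\ne0$ and that
some $H$-conjugate of $G_2$ lies in $G_1$. Then
\[
\partial(G_1,G_2)\ge\frac{\log p}{2d}.
\]
\end{lemma}

\begin{proof}
Write $O$ and $O'$ for the integers of $\F$ and $\F'$. We first prove the
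following claim.

\emph{Let $\G/O$ be finite flat of $p$-power order, with closed flat subgroups
$\G_1,\G_2$ over $O'$. Let $\chi(\tau)$ be the number of $\C_p$-points common to
$\G_1$ and $\tau\G_2$. If $\chi(1)=1$ and $\chi$ is not constant on $H$, then
$w=\Delta(\G/\G_1)/\Delta(\G_2)$ satisfies $|w|\le\eta^{q/2}$.}

By \eqref{measure}, we can write $\Delta(\G/\G_1)\mathbf 1_{\G_1}=\sum_ja_jf_j$
with $a_j\in O'$ and $f_j\in O(\G)$. Take $\Delta(\G_2)=\varpi^k$. Again by
\eqref{measure}, the elements $b_j=\varpi^{-k}\sum_{y\in\G_2(\C_p)}f_j(y)$ lie in
$O'=O[\varpi]$. Put $t_\tau=\tau\varpi/\varpi-1$. Since the $f_j$ are defined
over $O$,
\[
w\chi(\tau)=(1+t_\tau)^k\sum_ja_j\,\tau(b_j).
\]
Hence $w\chi(\tau)=\Pi(t_\tau)$ for a polynomial $\Pi\in O'[X]$. After division
by $\prod_\tau(X-t_\tau)$, we may assume $\deg\Pi<q$.

Choose $t\in O'$ with $|t|=\eta$. The $q$ elements $t_\tau/t$ are integral and
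have distinct reductions. So $w^{-1}\Pi(tX)$ has integral coefficients, by
Lagrange interpolation. As $\chi(\tau)$ is a power of $p$, the reduction of this
polynomial takes only the values $0$ and $1$ at these $q$ points, and it takes
both. Its degree $i$ is therefore at least $q/2$. The coefficient of $X^i$ now
shows that $|w|\le\eta^i\le\eta^{q/2}$, which proves the claim.

If $G_2^f\neq0$, the lemma follows by applying the claim to the closures of
$G^f$, $G_1^f$ and $G_2^f$.

Suppose that $G_2^f=0$, so that $\partial(G_1,G_2)=\delta(G)-\delta(G_1)$. Put
$G^t=G^f\cap\mathbb T$. On subgroups of $G^t$, the function $\delta$ is the
logarithm of the order. If $G^t\not\subset G_1$, then \eqref{defect} gives
$\delta(G)\ge\delta(G_1+G^t)\ge\delta(G_1)+\log p$, and we are done. Otherwise we
divide by $G^t$, and so may assume $G^t=0$.

Now $\tilde B\to\tilde B/\G^f$ is an isomorphism on tori. Let
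$\tilde y\in\tilde B$ lift a point of $G$. Its conjugates over $\F$ differ from
it by elements of $G^f$, so its image in $\tilde B/\G^f$ is rational over $\F$.
That image is the sum of an integral point and a point of $\mathbb T(\F)$. The
map is finite, so the same is true of $\tilde y$. Thus every point of $G$ extends
to an integral point of the N\'eron model of $B$ over $O$. The closure $\G$ of
$G$ in that model is therefore finite flat. Apply the claim to $\G$ and the
closures of $G_1$ and $G_2$. Their invariants $\Delta$ depend only on their
identity components, so $-\log|w|=\partial(G_1,G_2)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We prove the following more general statement, for the class of fields
considered in \cite{ADZ}. It includes the compositum of $\Kab$ with all
extensions of $K$ of a given degree.

\begin{theorem}\label{general}
Theorem~\ref{main} holds with $\Kab$ replaced by any Galois extension $\KK/K$
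such that all $b$-th powers in $\Gal(\KK/K)$ are central. The constants then
depend only on $g$, $d$ and $b$.
\end{theorem}

The main step describes points of very small height and large order.

\begin{prop}\label{key}
There are $p_0,\kappa_1,\kappa_2$, depending only on $g,d,b$, with the following
property. Let $x\in\A(\Qbar)$ lie in the fiber $A$, and let $v$ be a place of $K$
above a prime $p>\max\{p_0,D(x),h(A)\}$. Assume that:
\begin{enumerate}
\item[(a)] $m_p(A)\le(2D(x))^{-\kappa_1}$;
\item[(b)] $A$ has no abelian subvariety of degree at most $p^{\kappa_2}$ other
than $0$ and $A$;
\item[(c)] $\hhat(x)\le p^{-\kappa_2}$, and $mx\neq0$ for
$1\le m\le p^{\kappa_2}$.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item[(1)] If $n_v(x)\ge1$, then $n_v([x])<n_v(x)$.
\item[(2)] Suppose $n_v(x)=0$, and let $\sigma$ be the $b$-th power of a
Frobenius element. For a proportion greater than $1/2$ of the
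$\iota\in\Sigma_v$, the variety $A$ has good reduction at $\iota$, and there are
an integer $1\le a\le p^{\kappa_2}$ and an isogeny $\phi:A\to\sigma_\iota A$ such
that $\phi x=a\,\sigma_\iota x$ and $\phi$ reduces at $\iota$ to $a\Fr$. Here
$\Fr$ is the $q^b$-power Frobenius morphism.
\end{enumerate}
\end{prop}

Reduction is injective on N\'eron--Severi groups and on torsion of order prime to
$p$. So an isogeny as in (2) satisfies
\begin{equation}\label{lift}
\hhat(\phi y)=a^2q^b\,\hhat(y),\qquad \phi T=a\,\sigma_\iota T
\end{equation}
for all $y\in A(\Qbar)$ and all torsion points $T$ of order prime to $p$.

\begin{proof}
Call a quantity \emph{moderate} if it is at most $p^\kappa$, where $\kappa$
depends only on $g,d,b$, and not on $\kappa_1$ or $\kappa_2$. These two exponents
are chosen at the end, large in terms of the finitely many $\kappa$ that occur.
By Lemma~\ref{size}, $L$ has moderate size. By (b) and (c), both conclusions of
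Lemma~\ref{det} are impossible for the point $x$ on $A$ when $\Theta$ is moderate
and $\hhat_M$ is at most a moderate multiple of $\hhat$.

Let $x'\in A'$ be a conjugate of $x\in A$ over $K$. For $\phi:A\to A'$, let
$|\phi|$ be the least $t$ such that $tL-\phi^*L'$ is nef. We call $\phi$ moderate
if $|\phi|$ is. This property is preserved by sums, composites and conjugation.
The graph of a moderate $\phi$ has moderate degree, and by B\'ezout so does its
kernel, counting all components. By (b) and (c),
\begin{equation}\label{unique}
\text{a nonzero moderate $\phi$ is an isogeny, and $\phi x\ne0$.}
\end{equation}
Say that $x'$ is \emph{linked} to $x$ if $\phi x=ax'$ for some moderate $\phi$
and moderate integer $a\ge1$. By \eqref{unique}, $\phi/a$ is then a quasi-isogeny
which depends only on $x'$.

\medskip\noindent\emph{Producing linked conjugates.}
Put $n=n_v(x)$. If $n\ge1$, let $\sigma\in W_{n-1}$ and $Q=1$. If $n=0$, let
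$\sigma$ be as in (2) and $Q=q^b$. We claim:
\begin{equation}\label{linked}
\begin{gathered}
\text{if $\sigma_\iota x=x'$ for a proportion at least $p^{-d-2}$ of the
$\iota$,}\\
\text{then $x'$ is linked to $x$.}
\end{gathered}
\end{equation}

Fix such an $\iota$. Put $\F_\iota=\breve K_v\cdot\iota K(x)$, and let
$\F_\iota^+$ be its unique extension of degree $4$. By Lemmas~\ref{level}
and~\ref{LT}, there is a moderate $\Theta$ such that
\begin{equation}\label{congruence}
|\sigma z-z^Q|\le e^{-1/\Theta}\qquad\text{for all integral }z\in\F_\iota^+.
\end{equation}
For sections $s_0,s_1$ of $L$ over $\F_\iota^+$, consider the section
\[
\Phi=s_0^Q\boxtimes\sigma s_1-s_1^Q\boxtimes\sigma s_0
\]
of $L^Q\boxtimes L'$ on $A\times A'$. Applying \eqref{congruence} to the value of
$s_1/s_0$ or $s_0/s_1$, we get
\begin{equation}\label{Phi}
\|\Phi(mx,mx')\|\le e^{-1/\Theta}\max\{\|s_0\|,\|s_1\|\}^{Q+1}
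\qquad\text{for }m\in\Z.
\end{equation}

Since $A[L]=A[4]$ is rational over $\F_\iota$, the theta group contains elements
$U,U'$ of order $4$, rational over $\F_\iota^+$, whose commutator is
$\sqrt{-1}$. Let $s_0$ be an eigenvector of $U$, and put $s_1=U's_0$. These two
sections have the same norm. They are orthogonal, because $U$ is an isometry and
the difference of their eigenvalues is a unit. The same holds for $\sigma s_0$
and $\sigma s_1$, so $\|\Phi\|=\|s_0\|^{Q+1}$.

Lemma~\ref{det} and (c) now give $m(x,x')\in C$, where $C\neq A\times A'$ and both
$m$ and $\deg C$ are moderate. By (b) and (c), $C$ projects onto $A$. Hence $C$
does not contain $0\times A'$. By (b) and B\'ezout, the projection
${\rm pr}_1:C\to A$ is therefore an isogeny of moderate degree $a_0$. Define
$\phi_0:A\to A'$ by $\phi_0\circ{\rm pr}_1=a_0\,{\rm pr}_2$. Then
\[
|\phi_0|\le g\,(\phi_0^*L'\cdot L^{g-1})\le ga_0\deg C,
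\qquad m\phi_0x=ma_0x'.
\]
This proves \eqref{linked}.

\medskip\noindent\underline{\textbf{Case 1:}} $n=0$.

\smallskip
We first show that $A$ has bad reduction at a proportion less than $1/10$ of the
$\iota$. Suppose not. The ramification indices of the $\F_\iota$ are moderate. So
by \eqref{period} there is a moderate integer $N$ such that
$0<\lambda_{1,\iota}\le N/2$ for a proportion at least $1/20$ of the $\iota$.

For such an $\iota$, let $y_1$ be a shortest nonzero vector of $Y$. Since
$0<[y_1/N,y_1]\le1/2$, there is $t\in A[N]$ for which $[\trop t+\nu,y_1]$ is at
distance at least $1/4$ from $\Z$. For $y\in A(\F_\iota)$ we have
$[\trop y,y_1]\in\Z$, and therefore
\[
\dist(\trop(y+t)+\nu,Y)^2\ge\frac1{16\lambda_1}.
\]
By \eqref{theta}, the norm of the section $U_t\theta^{4N}$ of $L^N$ at each point
of $A(\F_\iota)$ is at most $|\varpi_\iota|^{1/4}$ times its supremum. This
contradicts Lemma~\ref{det}.

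Next discard those $\iota$ for which the value $\sigma_\iota x$ is taken with
proportion less than $1/(10D(x))$. By \eqref{few}, their total proportion is at
most $1/10$. Each remaining value $x'$ is linked to $x$, say $\phi x=ax'$.

Consider the $\iota$ of good reduction for which $\sigma_\iota x=x'$, but $\phi$
does not reduce to $a\Fr$. The reduction of $L'$ is very ample. So we can choose
integral sections $s_0,s_1$ over $\F_\iota$ for which $(a,\phi)^*\Phi$ has
nonzero reduction. This section of $[a]^*L^Q\otimes\phi^*L'$ then has norm $1$.
By \eqref{Phi}, it has norm at most $e^{-1/\Theta}$ on $\Z x$. By
Lemma~\ref{det}, these $\iota$ have proportion less than $1/(10D(x))$. Summing
over $x'$, we have excluded a proportion at most $3/10$ in all. This proves (2).

\medskip\noindent\underline{\textbf{Case 2:}} $n\ge1$.

\smallskip
Put $H=W_{n-1}/W_n$. For each $\tau\in H$, discard those $\iota$ for which the
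value $\tau_\iota x$ is taken with proportion less than $1/(2qD(x))$. There
remains a set $\Omega$ of proportion at least $1/2$.

Fix $\iota\in\Omega$. By \eqref{linked}, every $\tau_\iota x$ is linked to $x$.
Let $\psi_\tau:A\to\tau_\iota A$ be the corresponding quasi-isogeny. By
\eqref{unique},
\[
\psi_{\tau\tau'}=\tau_\iota(\psi_{\tau'})\circ\psi_\tau .
\]
Take $\F'\supset\F_\iota$ as in Lemma~\ref{LT}, and put $\F=(\F')^H$. By the last
relation, the image of $A$ in $\prod_{\tau\in H}\tau_\iota A$ under a multiple of
$(\psi_\tau)$ descends to an abelian subvariety $B/\F$ of the Weil restriction.
Over $\F'$ it is isogenous to $A$, and $\tau\in W_{n-1}$ acts on
$V_\ell B=V_\ell A$ by
\[
r(\tau)=\psi_\tau^{-1}\circ\tau_\iota .
\]
The variety $B$ becomes semistable over $\F'$, which has $p$-power degree. It
also becomes semistable over $\F(B[12])$, which has degree less than $p$ if $p_0$
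is large. The inertia elements acting unipotently form an open normal subgroup
\cite[IX]{SGA}, whose index divides both degrees. So $B$ is semistable over $\F$,
and $r(\tau)=1$ on $V_\ell A$ for $\ell\ne p$.

Suppose that, for some $\iota\in\Omega$, the lattice $T_pA$ is stable under
$r(W_{n-1})$. Then each $\psi_\tau$ is an isomorphism which agrees with
$\tau_\iota$ on torsion of order prime to $p$. It respects the level structures
and the $\ell$-adic Weil pairings, and hence the polarizations. So $\tau_\iota$
fixes the point of $S$ below $x$. It then acts trivially on $V_\ell A$, which
forces $\psi_\tau=1$. Thus $\tau_\iota x-x$ is torsion for all $\tau\in W_{n-1}$,
and (1) follows.

It remains to rule out that $T_pA$ is unstable for every $\iota\in\Omega$. For a
lattice $\Lambda\subset V_pA$, let $A_\Lambda$ be the corresponding variety in
the $p$-power isogeny class of $A$. Put $\epsilon(\Lambda)=m_p(A_\Lambda)\ge0$.
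By \eqref{isogeny},
\begin{equation}\label{submodular}
\epsilon(\Lambda+\Lambda')+\epsilon(\Lambda\cap\Lambda')
+\int_{\Sigma_p}\partial_\iota(\Lambda,\Lambda')
=\epsilon(\Lambda)+\epsilon(\Lambda'),
\end{equation}
where $\partial_\iota\geq0$ is computed for the images of $\Lambda$ and
$\Lambda'$ in $A_{\Lambda\cap\Lambda'}$. The lattice $r(\tau)T_pA$ corresponds to
$\tau_\iota A$. So it has $\epsilon=m_p(A)$, and it depends only on
$\tau_\iota x$.

Fix generators $\tau_1,\dots,\tau_f$ of $H$, with $f\le d$. For
$\iota\in\Omega$, the group $H$ acts through $r$ on the lattices that are stable
under the Galois group of $\F'$. Let $\Lambda_-$ be the intersection of the
conjugates of $T_pA$. The $\psi_\tau$ have moderate denominators, so the length
of $T_pA/\Lambda_-$ is bounded in terms of $g,d,b$.

Start with $\Lambda=T_pA$ and perform the following step. Let
$\Lambda_1=\Lambda,\Lambda_2,\dots$ be the images of $\Lambda$ under the elements
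$\tau_1^{i_1}\cdots\tau_f^{i_f}$ with $0\le i_1,\dots,i_f<2g$. Their sum
$\Lambda_+$ is $H$-stable, by the Cayley--Hamilton theorem. Let $i$ be least such
that $\Lambda_1+\dots+\Lambda_i=\Lambda_+$, and put
\[
\Lambda'=\Lambda_1+\dots+\Lambda_{i-1},\qquad\Lambda''=\Lambda_i.
\]
If $\Lambda'\cap\Lambda''=\Lambda_-$, stop. Otherwise repeat the step with
$\Lambda'\cap\Lambda''$ in place of $\Lambda$.

At each stage, $\Lambda$ strictly contains $\Lambda_-$ and lies in a conjugate of
$T_pA$. It is therefore not $H$-stable, and $i\ge2$. The length of
$\Lambda/\Lambda_-$ decreases, so the process stops after a bounded number of
steps. At the end, replace $B$ by an isogenous variety over $\F$ with Tate module
$\Lambda_-$. Lemma~\ref{drop} applies to $G=\Lambda_+/\Lambda_-$,
$G_1=\Lambda'/\Lambda_-$ and $G_2=\Lambda''/\Lambda_-$, and gives
\[
\partial_\iota(\Lambda',\Lambda'')\ge\frac{\log p}{2d}.
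\]

The lattices $\Lambda'$ and $\Lambda''$ are built by a bounded number of sums and
intersections from lattices $r(\tau)T_pA$, where $\tau$ is a word of bounded
length in $\tau_1,\dots,\tau_f$. So there is $\kappa_0=\kappa_0(g,d,b)$ with two
properties. By \eqref{few}, at most $(2D(x))^{\kappa_0}$ pairs
$(\Lambda',\Lambda'')$ occur as $\iota$ varies. By \eqref{submodular}, each of
them satisfies $\epsilon(\Lambda')+\epsilon(\Lambda'')\le\kappa_0m_p(A)$. Summing
\eqref{submodular} over these pairs, we find
\[
\frac{\log p}{4d^2}\le\mu(\Omega)\frac{\log p}{2d}
\le\kappa_0(2D(x))^{\kappa_0}m_p(A).
\]
This contradicts (a) when $\kappa_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
By Zarhin's trick \cite{Za1}, there are a principal polarization on
$(A\times\hat A)^4$ and an isogeny from $A^8$, both defined over $F$, under which
this polarization pulls back to that of $\mathcal L^{\boxtimes8}$. Also
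$\hF(\hat A)=\hF(A)$ \cite{Ry2}. So it suffices to treat principally polarized
varieties, which we do by induction on $g$.

Replace $F$ by $F(A[12])$, which multiplies $D$ by a bounded factor. Then $A$ is
the fiber of $\A$ over a point $s$, and $D(P)\le D$. By \eqref{budget}, at most
$c(g)(2D^2)^{\kappa_1}h(A)$ primes $p$ have $m_p(A)>(2D^2)^{-\kappa_1}$. By
Chebyshev's estimate, there are two other primes $p\neq p'$ with
\[
\max\{p_0,D^2,h(A)\}<p,p'\le X,
\]
where $X$ is bounded by a power of $2Dh(A)$. Choose places $v\mid p$ and
$v'\mid p'$ of $K$. We must bound $\hhat(P)$ below by a fixed power of $1/X$.

\smallskip\noindent\emph{Subvarieties of small degree.}
Suppose that $A$ has an abelian subvariety $A_1\ne0,A$ of degree at most
$X^{\kappa_2}$, and let $A_2$ be its complement. The two induced polarizations
have the same Euler characteristic $\chi\le X^{\kappa_2}$, and $A_1\cap A_2$ has
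order $\chi^2$ and is killed by $\chi$ \cite[\S12.1]{BiL}. The norm endomorphisms
therefore give $\chi P=P_1+P_2$, with $P_i\in A_i(F)$ and
$\hhat(P_1)+\hhat(P_2)=\chi^2\hhat(P)$.

Dividing $A_i$ by a maximal isotropic subgroup, of order $\chi$, gives a
principally polarized variety $A_i'$ and preserves the height of $P_i$. All this
is defined over $F(A[\chi])$, of degree at most $\chi^{4g^2}$ over $F$. Moreover,
\[
\hF(A_1')+\hF(A_2')\le\hF(A)+2\log\chi .
\]
One of the $P_i$ is not torsion, and the induction hypothesis finishes the proof.
From now on we may assume hypothesis (b) of Proposition~\ref{key}, at both $v$
and $v'$.

\smallskip\noindent\emph{Removing torsion.}
Replace $P$ by the sum of its distinct conjugates under the stabilizer of $[P]$
in $\N$. This multiplies $\hhat(P)$ by a factor between $1$ and $D^2$. We still
have $D(P)\le D$, and now every element of $\N$ that fixes $[P]$ also fixes $P$.
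Put $m=n_v([P])$. We construct a non-torsion point $R$ on a conjugate of $A$ such
that
\begin{equation}\label{R}
D(R)\le D^2,\qquad n_v(R)=n_v([R])=m,\qquad \hhat(R)\le X^{\kappa}\hhat(P),
\end{equation}
where $\kappa$ depends only on $g,d,b$.

For $\gamma\in W_m$, the point $T_\gamma=\gamma_\iota P-P$ is torsion. It is
independent of $\iota\in\Sigma_v$, because the $\gamma_\iota$ fix $[P]$ and agree
modulo $\N$. Its order is a power of $p$, because $\gamma_\iota$ fixes all
torsion of order prime to $p$ and some $\gamma_\iota^{p^k}$ fixes $P$. Let $T$ be
one of the finitely many $T_\gamma$ with the largest order. Then $D(T)\le D^2$.

If the order of $T$ is at most $X^{\kappa_2}$, let $R$ be $P$ multiplied by that
order. This satisfies \eqref{R}.

Otherwise, Proposition~\ref{key} applies to $T$ at $v'$. Since $T$ has order
prime to $p'$, we have $n_{v'}(T)=n_{v'}([T])$. So $n_{v'}(T)=0$ by part (1).
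Part (2) and \eqref{lift} give $\rho\in\Gal(\Qbar/K)$, an isogeny
$\phi:A\to\rho A$, and integers $1\le a\le X^{\kappa_2}$ and $1<Q\le X^{db}$,
such that
\[
\hhat\circ\phi=a^2Q\,\hhat,\qquad
\phi T_\gamma=a\,\rho T_\gamma\quad\text{for all }\gamma\in W_m.
\]
Put
\[
R=a\,\rho P-\phi P.
\]
The two terms have different heights, so $R$ is not torsion. It is rational over
$K(P,\rho P)$, so $D(R)\le D^2$. The height bound in \eqref{R} follows from the
parallelogram law.

For $\gamma\in W_m$ we have $\gamma_\iota\rho=\rho\gamma_{\iota\rho}$. So
$\gamma_\iota$ fixes $s$, $\rho s$ and $\phi$, and
\[
\gamma_\iota R-R=a\,\rho T_\gamma-\phi T_\gamma=0.
\]
Thus $n_v([R])\le n_v(R)\le m$. Suppose that $n_v([R])<m$, and let
$\tau\in W_{m-1}$. Every $\tau_\iota$ fixes $\rho s$, so every $\tau_\iota$ also
fixes $s$ and $\phi$. Modulo torsion we then have
$a\rho(\tau_{\iota\rho}P-P)=\phi(\tau_\iota P-P)$, and so
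\[
\hhat(\tau_{\iota\rho}P-P)=Q\,\hhat(\tau_\iota P-P)
\qquad\text{for all }\iota\in\Sigma_v.
\]
Taking the maximum over $\iota$ shows that all these heights vanish. Then
$W_{m-1}$ fixes $[P]$, contrary to the definition of $m$. This proves \eqref{R}.

\smallskip\noindent\emph{Conclusion.}
If $\hhat(R)\le p^{-\kappa_2}$, then Proposition~\ref{key} applies to $R$ at $v$.
For $m\ge1$, part (1) contradicts \eqref{R}. For $m=0$, part (2) and \eqref{lift}
give $q^b\hhat(R)=\hhat(R)$, which is impossible. Hence
$\hhat(R)>X^{-\kappa_2}$, and the theorem follows from \eqref{R}.
\end{proof}

\section{Proof of Theorem~\ref{torsion}}

Take $\KK=\Kab$ and $b=1$, and make the same reductions as in the last proof.
Zarhin's trick introduces no factor with complex multiplication. Since the
constants may now depend on $K$, the Chebotarev theorem allows us to choose $p$
and $p'$ split completely in $K$.

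If $A$ has an abelian subvariety $A_1\neq0,A$ of degree at most $X^{\kappa_2}$, we
use induction and the isogeny $A\to A_1'\times A_2'$ constructed above, which has
degree $\chi^{2g}$. So we may assume hypothesis (b) of Proposition~\ref{key}.

It suffices to show that every torsion point of $A(F)$ has order at most
$X^{2\kappa_2}$. Suppose not. After exchanging $p$ and $p'$ if necessary, there
is a torsion point $T\in A(F)$ whose order is prime to $p$ and greater than
$X^{\kappa_2}$. As before, Proposition~\ref{key}(1) gives $n_v(T)=0$.

Let $\sigma$ be a Frobenius element of $K_v=\Q_p$, and let $t$ be an inertia
element that generates tame inertia. Apply Proposition~\ref{key}(2) to $\sigma$
and to $\sigma t$. We obtain an $\iota$ at which $A$ has good reduction $\bar A$,
and at which $\Fr:\bar A\to\bar A^{(p)}$ lifts to quasi-isogenies from $A$ to
both $\sigma_\iota A$ and $(\sigma t)_\iota A$.

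Let $\F=\breve\Q_p\cdot\iota K(T)$, a tame extension of $\breve\Q_p$. Let
$V=H^1_{\rm cris}(\bar A)[1/p]$, with its Frobenius $\varphi$. By the comparison
theorem of Berthelot--Ogus \cite{BO}, the Hodge filtration of $A$ is a subspace
$\Fil\subset V\otimes\F$ of dimension $g$. The two lifts show that $\Fil$ is
stable under $\varphi\otimes\sigma$ and $\varphi\otimes\sigma t$. It is therefore
stable under $1\otimes t$. So $\Fil=V_1\otimes\F$ for a $\varphi$-stable subspace
$V_1\subset V$.

The filtered isocrystal $(V,\Fil)$ is weakly admissible, so the slopes of $V_1$
have sum at least $g$. The slopes of $V$ lie in $[0,1]$ and have sum $g$. Hence
$V_1$ is exactly the part of $V$ of slope $1$, and every endomorphism of $\bar A$
preserves $\Fil$. By \cite[Theorem 3.15]{BO}, such an endomorphism lifts to $A$
after multiplication by a power of $p$. By Tate's theorem \cite{Ta}, $\bar A$ has
complex multiplication. So $A$ has complex multiplication too, contrary to
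hypothesis. \qed

\end{document}
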